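\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Zm}{{\mathbb Z}}
\newcommand{\Em}{{\mathbb E}}
\newcommand{\Pm}{{\mathbb P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\eps}{\epsilon}
\newcommand{\var}{\mathop{\rm var}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1:} }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp error exponents and limit laws for\\ a random Hamilton-Jacobi equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the homogenization error for a convex Hamilton-Jacobi equation with a
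bounded, time-independent random potential in dimension $d\ge2$. Suppose the
potential comes within $s$ of its minimum with probability of order $s^\theta$.
We show that the error is $O(\eps^{1/2}+\eps^{d/(d+\theta)})$ up to logarithms,
uniformly over Lipschitz data. For $\theta>d$ this exponent is optimal, and we
find the limit law of the rescaled error at each point where the data are
differentiable. For an isotropic potential with $\theta>(3d+1)/2$ we also find the
exact fluctuation exponent, wandering exponent and limit law of the minimal
action at small positive speeds. The proofs reduce the control problem, with
error $O(\sqrt{t\log t})$, to the choice of one point at which to wait.
\end{abstract}

\section{Introduction}

For $d\ge2$ and a payoff $g:\Rm^d\to\Rm$, consider the random control problem
\[
u(t,x)=\sup_{y\in\Rm^d}\{g(y)-A(t;x,y)\},\qquad
A(t;x,y)=\inf_\gamma\cL(\gamma),
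\]
where the infimum is over Lipschitz paths $\gamma:[0,t]\to\Rm^d$ from $x$ to $y$, and
\[
\cL(\gamma)=\int_0^t K(\gamma'(r),\gamma(r),\omega)+V(\gamma(r),\omega)\,dr .
\]
We usually omit the sample $\omega$ from the notation. The rescaled value function is
\[
w^\eps(t,x)=\sup_{y\in\Rm^d}\{g(y)-\eps A(t/\eps;x/\eps,y/\eps)\}.
\]
When the coefficients are regular, it is the viscosity solution of
\[
w^\eps_t=H(Dw^\eps,x/\eps,\omega),\qquad w^\eps(0,\cdot)=g,
\]
where $H=K^*-V$ and $K^*$ is the Legendre transform of $K$ in the velocity. By the
homogenization theorems of \cite{RT,Soug}, $w^\eps$ converges as $\eps\to0$ to
\begin{equation}\label{hopflax}
\bar w(t,x)=\sup_{y\in\Rm^d}\Big\{g(y)-t\bar L\Big(\frac{y-x}{t}\Big)\Big\},
\qquad \bar L(v)=\lim_{t\to\infty}\frac{A(t;0,tv)}{t}.
\end{equation}
The effective Hamiltonian $\bar H$ is the Legendre transform of $\bar L$.

One would like to know the size of $w^\eps-\bar w$, its mean, and its limit law.
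Rezakhanlou \cite{Rez} proved a central limit theorem at scale $\eps^{1/2}$ for $d=1$.
Matic and Nolen \cite{MN} showed that for $d\ge2$ and a two-valued potential the
variance of $w^\eps$ is $O(\eps/|\log\eps|)$. They left the bias and the rate of
convergence open. Here we bound both for a general class of media. For potentials
which rarely come close to their minimum, we answer all three questions.

We make the following assumptions. Let $Q_k=k+[0,1)^d$ for $k\in\Zm^d$.
\begin{enumerate}
\item[(A1)] The variables $\omega=(\omega_k)_{k\in\Zm^d}$ are independent and
identically distributed in a standard Borel space. The functions $K$ and $V$ are
Borel and stationary under integer translations. For some $\rho\ge\sqrt d$, their
values at $x$ depend only on those $\omega_k$ with $|k-x|\le\rho$.
\item[(A2)] We have $0\le V\le1$. The function $K$ is convex in $v$, vanishes at $v=0$,
and satisfies $K_-(|v|)\le K(v,x,\omega)\le K_+(|v|)$, where
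$K_\pm:[0,\infty)\to[0,\infty)$ are nondecreasing and $K_-(r)/r\to\infty$ as $r\to\infty$.
\item[(A3)] There are $\theta\ge0$ and $c>0$ such that
$\Pm(\inf_{Q_0}V<s)\ge cs^\theta$ for $0<s\le1$.
\end{enumerate}
We complete $\Pm$, so that infima over paths are measurable. Two examples will be used.
In the \emph{cube model}, $K=K(v)$ is deterministic and $V=\omega_k\in[0,1]$ on $Q_k$.
After subtracting a constant from $V$ and rescaling the cost, the model of
\cite{MN} is a cube model with $\theta=0$. In the \emph{ball model}, $K=|v|^2/2$ and
\[
V(x)=\min\big(\{s:\ (y,s)\in\Pi,\ |x-y|<1\}\cup\{1\}\big),
\]
where $\Pi$ is a Poisson process on $\Rm^d\times(0,1)$ with intensity
$\theta s^{\theta-1}\,dy\,ds$ and $\theta>0$. Here $\omega_k$ is the part of $\Pi$
above $Q_k$. The law of this potential is invariant under all rigid motions.

Our first result is a uniform error estimate.

\begin{theorem}\label{thm:rate}
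Assume (A1)--(A3). The limit $\bar L(v)$ in (\ref{hopflax}) exists almost surely and is
deterministic. For all $\Lambda,S,q\ge1$ there is $C$ such that, for $0<\eps\le1/2$,
the following holds with probability at least $1-C\eps^q$. For every
$\Lambda$-Lipschitz $g$, all $0<t\le S$ and all $|x|\le S$,
\[
-C\sqrt{\eps|\log\eps|}\le\bar w(t,x)-w^\eps(t,x)
\le C\sqrt{\eps|\log\eps|}+C\big(\eps^d|\log\eps|\big)^{1/(d+\theta)} .
\]
\end{theorem}

In particular, the error and the bias in the model of \cite{MN} are
$O(\sqrt{\eps|\log\eps|})$. For $\theta>d$ the last term dominates, and we can identify
the error to leading order. Define
\[
\mu(z)=\inf_{T>0}T\bar L(z/T),\qquad z\in\Rm^d .
\]
This is the effective cost of the displacement $z$ when time is unlimited. The
\emph{flat spot} $\{\bar H=0\}$ is the set of $\eta$ such that $\eta\cdot z\le\mu(z)$
for all $z$. In the next theorem it contains a neighborhood of the origin, by
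Lemma \ref{lem:remove}.

\begin{theorem}\label{thm:rest}
Consider the cube model with $\Pm(\omega_0\le s)\sim\lambda s^\theta$ as $s\to0$, where
$\lambda>0$ and $\theta>d$. Let $t>0$, and let $g$ be Lipschitz and differentiable at $x$,
with $\eta=Dg(x)$. Put
\[
E_\eps=\eps^{-d/(d+\theta)}\big(\bar w(t,x)-w^\eps(t,x)\big).
\]
\begin{enumerate}
\item[(i)] Suppose that $y=x$ is the only maximizer in (\ref{hopflax}) and that
$\eta\cdot z<\mu(z)$ for all $z\ne0$. Then $E_\eps$ converges in law, with all moments,
to a variable $Y$ with $\Pm(Y>a)=\exp(-\beta a^{d+\theta})$ for $a\ge0$, where
\[
\beta=\frac{\lambda}{t^\theta}\,\frac{\Gamma(\theta+1)\Gamma(d+1)}{\Gamma(\theta+d+1)}\,
\big|\{z:\mu(z)-\eta\cdot z\le1\}\big| .
\]
\item[(ii)] In every other case, $E_\eps\to0$ in $L^q$ for all $q<\infty$.
\end{enumerate}
\end{theorem}

Case (i) occurs for $g(y)=\eta\cdot y$ whenever $\eta$ is in the interior of the flat spot.
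Thus the exponent in Theorem \ref{thm:rate} is optimal for $\theta>d$. For these data
$\var u(t,0)$ has order $t^{2\theta/(d+\theta)}\gg t$, so the sublinear bound of \cite{MN}
does not extend to all bounded potentials.

In case (i) the optimal macroscopic trajectory is at rest. The third theorem shows
that superlinear variance, with a different exponent, also occurs along
trajectories of positive speed. Write $c_d$ for the volume of the unit ball.

\begin{theorem}\label{thm:slow}
Consider the ball model with $\theta>(3d+1)/2$, and set
\[
\chi=\frac{2\theta-d-1}{2\theta+d-1},\qquad \xi=\frac{2\theta-1}{2\theta+d-1}.
\]
There are constants $\mu_0,\kappa\in(0,\infty)$ such that the following hold whenever
$0<|v|<1/\kappa$.
\begin{enumerate}
\item[(i)] We have $\bar L(v)=\mu_0|v|$. As $t\to\infty$, the variable
$t^{-\chi}(A(t;0,tv)-t\bar L(v))$ converges in law, with all moments, to $Y$ with
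$\Pm(Y>a)=\exp(-\beta a^{\theta+(d-1)/2})$ for $a\ge0$, where
\[
\beta=\frac{c_d\,(|v|/2)^{(d+1)/2}}{\mu_0^{(d-1)/2}(1-\kappa|v|)^\theta}\,
\frac{\Gamma(\theta+1)\Gamma(\frac{d+1}2)}{\Gamma(\theta+\frac{d+1}2)} .
\]
\item[(ii)] For every $\delta>0$ there is $C$ such that, for large $t$, with probability at
least $1-\delta$, every path $\gamma$ from $0$ to $tv$ in time $t$ with
$\cL(\gamma)\le A(t;0,tv)+1$ satisfies
\[
C^{-1}t^\xi\le\max_{0\le r\le t}\dist\big(\gamma(r),[0,tv]\big)\le Ct^\xi .
\]
\end{enumerate}
\end{theorem}

These exponents satisfy the scaling relation $\chi=2\xi-1$. As $\theta$ varies, $\chi$
takes every value in $(1/2,1)$ and $\xi$ every value in $(3/4,1)$. In first passage
percolation one has instead $\chi\le1/2$ \cite{Kes}, and $\xi\le3/4$ in directions of
curvature \cite{NP}. The difference is that a path in the control problem has
time to spend, and can spend most of it at one place.

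The main idea is to treat travelling and waiting separately. The cost $A$ is very
sensitive to a single cube, because a path may stay there for a time of order $t$. We
introduce a cost $B_s$ in which the potential is lowered by $s$, waiting is free, and
jumps are allowed at a large price per unit length. It has bounded sensitivity to each
cube, uniformly in $s$ and in the speed, and we show that it is within
$O(\sqrt{t\log t})$ of its limit. We then recover $A$ by optimizing over the waiting
place. The concentration of $B_s$ comes from the convex distance inequality of
Talagrand \cite[Theorem 4.1.1]{Tal}.

\begin{theorem}\label{thm:tal}
Let $\Pm$ be a product measure on a finite product of probability spaces. For a
measurable set $U$, let
\[
d_T(\omega,U)=\sup_{\alpha_k\ge0,\ \sum\alpha_k^2\le1}\ \inf_{\omega'\in U}\
\sum_k\alpha_k1_{\{\omega_k\ne\omega_k'\}} .
\]
Then $\Pm(U)\,\Pm(d_T(\cdot,U)\ge a)\le e^{-a^2/4}$ for all $a\ge0$.
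\end{theorem}

The closest earlier work is that of Armstrong, Cardaliaguet and Souganidis \cite{ACS}.
They introduced a condition of the form (A3) and showed that, without one, convergence on
the flat spot can be arbitrarily slow. They found the exponent $d/(d+\theta)$ in the
discounted cell problem. For the initial value problem they obtained the exponent
$1/5$ for one sign of the error and $\min\{1/8,\,d/(3d+\theta)\}$ for the other.
Theorem \ref{thm:rate} replaces these by $1/2$ and $\min\{1/2,\,d/(d+\theta)\}$. Their
hypotheses allow level-set convex Hamiltonians and general finite range
dependence, while we use convexity and a product structure. We are not aware of an
earlier nondegenerate limit law for this homogenization error in a bounded, static,
finite range medium with $d\ge2$.

Several of our ideas have precedents. The bound on the mean of $B_s$ follows the
convex hull method of Alexander \cite{Alex}; see also Tessera \cite{Tes}. The strategy
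of travelling to a favorable place and staying there is familiar from Brownian motion
among obstacles \cite{Szn} and the parabolic Anderson model \cite{KLMS}. The balance
between a detour and an extreme value, which gives $\chi$ and $\xi$, appears for
heavy-tailed polymers in \cite{BBP,AL}.

We do not determine the optimal rate when $\theta\le d$. For small $\theta$ the exponent
$1/2$ is not expected to be sharp. In first passage percolation the linear variance bound
was improved by a logarithm in \cite{BKS}, and recently by a power for rotationally
invariant models in \cite{BSS,AB}. Those improvements are not used here.

Section \ref{sec:paths} defines $B_s$ and collects facts about paths. The three
theorems are proved in Section \ref{sec:main}, given an estimate on $B_s$ which is
proved in Section \ref{sec:tech}. Section \ref{sec:app} contains a counting argument
and two extreme value computations. The constants $c,C>0$ may change from line to line.

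\section{Properties of optimizing paths}\label{sec:paths}

Fix a speed $R\ge1$. We will choose a jump price $M\ge3$, depending on $R$, in
Lemma \ref{lem:jumps}.

A \emph{broken path} $\Gamma$ is a finite concatenation of Lipschitz arcs and
jumps. A jump is a straight segment traversed in zero time. The \emph{duration} of
$\Gamma$ is the total time taken by its arcs. We write $J(\Gamma)$ for the total length of
its jumps, and $|\Gamma|$ for the total length of its arcs and jumps. For $0\le s\le1$, define
\[
\cL_s(\Gamma)=MJ(\Gamma)+\sum_{\text{arcs }\gamma}\int K(\gamma',\gamma)+(V(\gamma)-s)_+\,dr .
\]
Let $B_s(t;x,y)$ be the infimum of $\cL_s(\Gamma)$ over broken paths from $x$ to $y$ of
duration \emph{at most} $t$.

\subsection*{Deterministic bounds}

The function $B_s$ is nonincreasing in $s$ and in $t$, and satisfies
\begin{equation}\label{sub}
0\le B_s(t;x,y)\le M|y-x|,\qquad B_s(t+t';x,z)\le B_s(t;x,y)+B_s(t';y,z).
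\end{equation}
Also $B_0\le A$. Since $K\ge|v|-C$, a broken path of duration at most $t$ has
\begin{equation}\label{length}
|\Gamma|\le\cL_s(\Gamma)+Ct .
\end{equation}
Since $K\ge M|v|-C$, replacing part of an arc by a jump raises the cost by at most $C$
times the time saved. Moving an endpoint costs one more jump. Therefore
\begin{equation}\label{lip}
|B_s(t;x,y)-B_{s'}(t';x',y')|\le C|t-t'|+M|x-x'|+M|y-y'|+t|s-s'| .
\end{equation}

When the average speed is bounded, expensive jumps give no advantage.

\begin{lemma}\label{lem:jumps}
If $M$ is large enough, depending only on $R$ and $K_\pm$, the following holds. Let $t>0$
and $|z-x|\le Rt$. Then $A(t;x,z)\le\cL_0(\Gamma)$ for every broken path $\Gamma$ from $x$ to
$z$ of duration exactly $t$.
\end{lemma}

\pf{Lemma \ref{lem:jumps}} The straight path gives $A(t;x,z)\le C_0t$ with
$C_0=K_+(R)+1$, so we may assume $\cL_0(\Gamma)\le C_0t$. If $M\ge4C_0$, then
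$J=J(\Gamma)\le t/4$. Choose $R_0$ with $K_-(R_0)\ge2C_0$. The speed along the arcs is at most
$R_0$ on a set of times of measure at least $t/2$. Choose a measurable subset of measure
$2J$, and traverse that part of the arcs twice as fast. This saves time $J$ and adds at most
$J(K_+(2R_0)+1)$ to the cost. Now replace each jump by motion at unit speed, which takes
total time $J$ and costs at most $J(K_+(1)+1)$. The result is a Lipschitz path of duration $t$.
Its cost is at most $\cL_0(\Gamma)$ provided that $M\ge K_+(2R_0)+K_+(1)+2$. \qed

We fix such an $M$. The next lemma expresses $A$ in terms of $B_s$ and one waiting place.

\begin{lemma}\label{lem:wait}
Let $0\le t_1\le t$, with $t>0$. If $|z-x|\le Rt$ and $V(y)\le s\le1$, then
\begin{equation}\label{upper}
A(t;x,z)\le ts+B_s(t_1;x,y)+B_s(t-t_1;y,z).
\end{equation}
If $\gamma:[0,t]\to\Rm^d$ joins $x$ to $z$, if $V\ge s\ge0$ along $\gamma$, and if $y=\gamma(t_1)$, then
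\begin{equation}\label{lower}
\cL(\gamma)\ge ts+B_s(t_1;x,y)+B_s(t-t_1;y,z).
\end{equation}
\end{lemma}

\pf{Lemma \ref{lem:wait}} Take competitors $\Gamma_1,\Gamma_2$ for the two terms $B_s$ in
(\ref{upper}). Join them by a constant arc at $y$, so that the total duration is $t$. We
have $V\le(V-s)_++s$, and waiting at $y$ costs at most $s$ per unit time. So the joined
path $\Gamma$ has $\cL_0(\Gamma)\le ts+\cL_s(\Gamma_1)+\cL_s(\Gamma_2)$, and Lemma \ref{lem:jumps} gives
(\ref{upper}). For (\ref{lower}), note that $\cL(\gamma)=ts+\cL_s(\gamma)$ and cut $\gamma$ at time $t_1$. \qed

We will also need to reroute a path around a family of small sets.

\begin{lemma}\label{lem:cut}
Let $\cW$ be a locally finite family of closed sets of diameter at most $D$, and let $\Gamma$
be a broken path from $x$ to $z$. There are distinct sets $W_1,\dots,W_k\in\cW$, with
$k\ge0$, and successive nonoverlapping pieces $\Gamma_0,\dots,\Gamma_k$ of $\Gamma$ such that:
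\begin{enumerate}
\item[(i)] $\Gamma_0$ starts at $x$, $\Gamma_k$ ends at $z$, and $W_i$ contains the end of
$\Gamma_{i-1}$ and the start of $\Gamma_i$;
\item[(ii)] except at its two ends, each piece avoids all members of $\cW$.
\end{enumerate}
Joining the pieces by jumps gives a broken path from $x$ to $z$, and these
jumps cost at most $MDk$.
\end{lemma}

\pf{Lemma \ref{lem:cut}} Parametrize $\Gamma$ continuously by elapsed time plus distance
jumped. Follow $\Gamma$ until it first meets a member $W_1$ of $\cW$, and skip to its last
visit to $W_1$. Continue until it first meets a member $W_2$ that has not yet been used, skip
to its last visit to $W_2$, and so on. After a skip, the path never returns to a set already
used. It meets finitely many sets, so the procedure ends. \qed

\subsection*{Wells}

For $0<\delta<1$, a \emph{$\delta$-well} in the cube model is a closed cube $\overline{Q_k}$
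with $\omega_k\le\delta$. In the ball model it is a closed unit ball centered at $y$, where
$(y,s)\in\Pi$ and $s\le\delta$. In both models $V>\delta$ outside the $\delta$-wells. Whenever we
discuss wells in the cube model, we assume $\Pm(\omega_0\le\delta)\le C\delta^\theta$ with $\theta>0$.

A short path cannot visit many wells. The following estimate, proved in Section
\ref{sec:app}, is a version of the greedy lattice animal bound \cite{Mar}.

\begin{lemma}\label{lem:chain}
There are $C$ and $\delta_0>0$ such that, for each $\delta\le\delta_0$, the following holds with
probability tending to one as $\ell\to\infty$. If $W_1,\dots,W_k$ are distinct $\delta$-wells and
\[
\dist(0,W_1)+\sum_{i=2}^k\dist(W_{i-1},W_i)\le\ell,
\]
then $k\le C\delta^{\theta/d}\ell$.
\end{lemma}

\section{Proofs of Theorems \ref{thm:rate}, \ref{thm:rest} and \ref{thm:slow}}\label{sec:main}

We call a function \emph{sublinear} if it is convex and positively homogeneous of
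degree one. All three proofs use the next proposition, which is proved in Section \ref{sec:tech}.

\begin{prop}\label{prop:core}
Assume (A1) and (A2). For $0\le s\le1$, the limit
\[
b_s(t,z)=\lim_{r\to\infty}r^{-1}\Em B_s(rt;0,rz)
\]
exists and is sublinear on $[0,\infty)\times\Rm^d$. For each $q$ there is $C$ such that, for
$n\ge2$, the event $\Omega_n$ on which
\[
|B_s(t;x,y)-b_s(t,y-x)|\le C\sqrt{n\log n}
\quad\text{for all } s\in[0,1],\ t\le n,\ |x|,|y|\le n
\]
has probability at least $1-Cn^{-q}$.
\end{prop}

The function $b_s$ inherits the monotonicity of $B_s$ and the bound (\ref{lip}).

\subsection*{The uniform estimate}

\pf{Theorem \ref{thm:rate}} By (A2) there is $C'\ge0$ such that
\begin{equation}\label{coercive}
A(t;x,y)\ge(\Lambda+1)|y-x|-C't,\qquad A(t;x,x)\le t .
\end{equation}
Take $R\ge C'+1$. In the supremum defining $w^\eps$, an endpoint with $|y-x|>Rt$ is then
worse than $y=x$, and can be discarded.

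Let $n=1/\eps$, which we may assume is large, and let $r=(C_1n^\theta\log n)^{1/(d+\theta)}$.
Every ball of radius $r/2$ contains at least $cr^d$ cubes at mutual distances greater than
$2\rho$. By (A1) and (A3), the probability that $V>r/n$ throughout this ball is at most
\begin{equation}\label{hole}
\exp\big(-cr^d(r/n)^\theta\big)=n^{-cC_1}.
\end{equation}
Take $C_1$ large and use a union bound over lattice centers. With probability at least
$1-Cn^{-q}$, every $x$ with $|x|\le Sn$ is within distance $r$ of a point $y$ with $V(y)\le r/n$.
Apply (\ref{upper}) with $s=r/n$ and $t_1=0$. For $0<t\le Sn$ and $|z-x|\le Rt$ we get
\begin{equation}\label{sandwich}
B_0(t;x,z)\le A(t;x,z)\le B_0(t;x,z)+(S+2M)r .
\end{equation}

We have $r=o(n)$. By (\ref{sandwich}), Proposition \ref{prop:core} and the Borel--Cantelli lemma,
$A(t;0,tv)/t$ converges almost surely to $b_0(1,v)$ for $|v|\le R$. As $R$ may be arbitrarily
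large, $\bar L(v)$ exists for every $v$, and
\begin{equation}\label{Lbar}
t\bar L(z/t)=b_0(t,z)\quad\text{if }|z|\le Rt .
\end{equation}
The bounds (\ref{coercive}) pass to the limit, so the supremum defining $\bar w$ can also be
restricted to $|y-x|\le Rt$. Now combine (\ref{sandwich}) and (\ref{Lbar}) on the event
$\Omega_{S(1+R)n}$, and multiply by $\eps$. Since $\eps r=C(\eps^d|\log\eps|)^{1/(d+\theta)}$, the theorem follows. \qed

Because $B_0\le A$, we have $T\bar L(z/T)\ge b_0(T,z)$ for all $T>0$. With (\ref{Lbar}) and
monotonicity in $T$, this shows that
\begin{equation}\label{mu}
\mu(z)=\inf_Tb_0(T,z)=\lim_{T\to\infty}b_0(T,z).
\end{equation}
Hence $\mu$ is sublinear and $M$-Lipschitz, and the limit is locally uniform in $z$.

\subsection*{Dependence on the depth of the well}

For the limit laws we must understand $b_s$ as $s\to0$. Put $m=1$ in the cube model and
$m=1/2$ in the ball model. Then, for $0<\delta\le1$,
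\begin{equation}\label{perlength}
K(v)+\delta/2\ge c\delta^m|v| .
\end{equation}
Set $\nu=\theta/d-m$. We have $\nu>0$ in Theorem \ref{thm:rest} and $\nu>1$ in Theorem \ref{thm:slow}.

\begin{lemma}\label{lem:remove}
Let $0<\delta\le\delta_0$, $0\le s\le\delta/2$, $T\ge0$ and $|e|=1$. There is
$\tau\le\min\{T,2M/\delta\}$, with $\tau\ge0$, such that
\begin{equation}\label{supergrad}
b_{s'}(\tau,e)\le b_s(T,e)-(s'-s)\tau+C\delta^\nu\qquad\text{for all }s'\in[0,\delta].
\end{equation}
The constant $C$ is independent of $\delta,s,T$ and $e$. Moreover, $\mu(z)\ge c|z|$ for all $z$.
\end{lemma}

\pf{Lemma \ref{lem:remove}} For large $n$, take a broken path $\Gamma$ from $0$ to $ne$, of
duration at most $nT$, with
\[
\cL_s(\Gamma)\le B_s(nT;0,ne)+1\le Mn+1 .
\]
Apply Lemma \ref{lem:cut} to the $\delta$-wells. On the retained arcs $V>\delta$, so
$(V-s)_+\ge\delta/2$. Their total duration $n\tau_n$ therefore satisfies
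$\tau_n\le\min\{T,2(M+1/n)/\delta\}$. By (\ref{perlength}), the retained pieces have total length
at most $Cn\delta^{-m}$. By Lemma \ref{lem:chain}, with probability tending to one, the number of
skips is at most $C\delta^\nu n$.

On the retained arcs, $(V-s')_+=(V-s)_+-(s'-s)$ for every $s'\le\delta$. The rerouted path thus gives
\[
B_{s'}(n\tau_n;0,ne)\le B_s(nT;0,ne)+1-(s'-s)n\tau_n+C\delta^\nu n .
\]
For each large $n$, choose a sample in $\Omega_{(1+T)n}$ for which this holds. Divide by $n$ and
pass to a subsequence along which $\tau_n$ converges. This proves (\ref{supergrad}).

For the last assertion take $s=0$ and a small fixed $\delta$. Suppose that the retained pieces
have total length at most $n/2$. By Lemma \ref{lem:chain}, the skips then cover a distance at most
$C\delta^{\theta/d}n<n/2$, with probability tending to one. This is impossible, since the
path reaches $ne$. So the retained length exceeds $n/2$, and (\ref{perlength}) gives
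$b_0(T,e)\ge c\delta^m$ for every $T$. \qed

Taking $\delta=\sqrt s$ and $s'=0$ in (\ref{supergrad}), and using homogeneity and (\ref{mu}), we
obtain for small $s$
\begin{equation}\label{cont}
b_s(T,z)\ge\mu(z)-C(s^{1/2}+s^{\nu/2})|z|\qquad\text{for all }T\ge0,\ z\in\Rm^d .
\end{equation}

\subsection*{The limit law at rest}

\pf{Theorem \ref{thm:rest}} Choose $R$ as in the proof of Theorem \ref{thm:rate}. Put
\[
n=1/\eps,\quad X=nx,\quad T=nt,\quad r=n^{\theta/(d+\theta)},\quad
g_n(z)=n\big(g(x+z/n)-g(x)\big).
\]
By (\ref{Lbar}),
\begin{equation}\label{error}
rE_\eps=\sup_{|z|\le RT}\{g_n(z)-b_0(T,z)\}-\sup_{|z|\le RT}\{g_n(z)-A(T;X,X+z)\}.
\end{equation}
We work on $\Omega_{C_2n}$ with $C_2$ large. Since $\theta>d$, the error in
Proposition \ref{prop:core} is $o(r)$. All terms written $o(\cdot)$ are bounded by deterministic
quantities of that order. In particular $E_\eps\ge-o(1)$, because $A\ge B_0$.

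For $1\le a\le n/r$, the argument for (\ref{hole}) and (\ref{sandwich}), applied to the ball of
radius $ar$ about $X$, gives $E_\eps\le Ca$ outside a further event of probability at most
$C\exp(-ca^{d+\theta})$. Also $|E_\eps|\le Cn/r$ for every sample, by (\ref{coercive}). As $q$ in
Proposition \ref{prop:core} is arbitrary, each moment of $E_\eps$ is bounded. It remains to prove
convergence in law.

\medskip\noindent\emph{A maximizer other than $x$.}
Suppose that $y_*\ne x$ is a maximizer in (\ref{hopflax}), and let $z_*=n(y_*-x)$. Fix
$\delta>0$. At least $cn(\delta r)^{d-1}$ cubes lie within distance $\delta r$ of the segment
$[X,X+z_*]$. The expected number of them with $\omega_k\le\delta r/n$ is at least
$c\delta^{d-1+\theta}n/r$, which tends to infinity. So, with probability tending to one, there
are $\alpha\in[0,1]$ and $y$ with $|y-X-\alpha z_*|\le\delta r$ and $V(y)\le\delta r/n$. Using
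(\ref{upper}) with $t_1=\alpha T$, and the homogeneity of $b_0$, we find
\[
A(T;X,X+z_*)\le b_0(T,z_*)+(t+2M)\delta r+o(r).
\]
Hence $E_\eps\le C\delta+o(1)$. Since $\delta$ is arbitrary, $E_\eps\to0$ in probability.

\medskip\noindent\emph{The upper bound when $x$ is the only maximizer.}
The first supremum in (\ref{error}) is now zero. For small $h>0$ we have
$g(x+hz)-g(x)\le b_0(t,hz)=hb_0(t/h,z)$. Letting $h\to0$ shows that
\[
N(z):=\mu(z)-\eta\cdot z\ge0 .
\]
For $D>0$ define
\[
Y^D_\eps=r^{-1}\inf_{|y|\le Dr}\{TV(X+y)+N(y)\}.
\]
Uniformly for $|y|\le Dr$, we have $g_n(y)=\eta\cdot y+o(r)$ and, by (\ref{mu}),
$b_0(T,y)=\mu(y)+o(r)$. Use $X+y$ as both the endpoint and the waiting place in (\ref{upper}).
This gives
\begin{equation}\label{restup}
E_\eps\le Y^D_\eps+o(1).
\end{equation}
In Section \ref{sec:app} we check that, for $a>0$,
\begin{equation}\label{restlaw}
\lim_{\eps\to0}\Pm(Y^D_\eps>a)=\exp\Big(-\frac\lambda{t^\theta}\int_{|y|\le D}(a-N(y))_+^\theta\,dy\Big).
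\end{equation}
If $N$ vanishes at a nonzero point, then $\{N\le a/2\}$ contains a half-infinite cylinder. The
integral diverges as $D\to\infty$, and so $E_\eps\to0$ in probability. This completes the
proof of (ii).

\medskip\noindent\emph{The lower bound in case (i).}
Here $N(z)\ge c|z|$. Fix $a>0$ and suppose that $E_\eps\le a$. There is a path $\gamma$ from $X$ to
$X+z$, of duration $T$ and with $|z|\le RT$, such that
\begin{equation}\label{nearopt}
\cL(\gamma)-g_n(z)\le ar+1 .
\end{equation}
Its length is $O(n)$ by (\ref{length}), so Proposition \ref{prop:core} applies to all its points.
Since $\cL(\gamma)\ge b_0(T,z)-o(r)$, we obtain
\[
b_0(t,z/n)-\big(g(x+z/n)-g(x)\big)\le o(1).
\]
Uniqueness of the maximizer and compactness give $|z|=o(n)$. Therefore
$g_n(z)=\eta\cdot z+o(1)|z|$ and $\cL(\gamma)=o(n)$.

Let $s$ be the minimum of $V$ along $\gamma$, attained at $X+y$. Then $Ts\le\cL(\gamma)$, so $s=o(1)$.
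By (\ref{lower}), (\ref{cont}) and (\ref{nearopt}),
\[
ar+o(r)\ge Ts+N(y)+N(z-y)-o(1)\big(|y|+|z-y|\big)\ge Ts+(1-o(1))N(y).
\]
It follows that $|y|\le Dr$ and $Y^D_\eps\le a+o(1)$, for any fixed $D$ that is large enough in
terms of $a$. Together with (\ref{restup}) and (\ref{restlaw}), this proves
\[
\lim_{\eps\to0}\Pm(E_\eps>a)=\exp\Big(-\frac\lambda{t^\theta}\int_{\Rm^d}(a-N(y))_+^\theta\,dy\Big).
\]
By homogeneity the integral equals $|\{N\le1\}|\int_0^a(a-h)^\theta\,d\,h^{d-1}\,dh$. Evaluating
this beta integral gives the stated value of $\beta$. \qed

\subsection*{The limit law at positive speed}

We now consider the ball model with $\theta>(3d+1)/2$, and take $R=5$. Fix a unit vector $e$.
By rotation invariance, $b_s(T,z)=|z|\,b_s(T/|z|,e)$ for $z\ne0$. Let
\[
\mu_s=\inf_Tb_s(T,e).
\]
Then $\mu_0>0$ by Lemma \ref{lem:remove}. Straight motion at speed $\sqrt2$ shows that
$\mu_0\le\sqrt2$. The constant $\kappa$ in the next lemma is the time spent travelling per unit
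of distance.

\begin{lemma}\label{lem:kappa}
There is $\kappa\in(1/5,\infty)$ such that, as $s\to0$,
\[
\mu_s=\mu_0-\kappa s+o(s),\qquad b_s(T,e)=\mu_0-\kappa s+o(s).
\]
For any $T_0>\kappa$, the second expansion is uniform in $T\ge T_0$. In particular,
$b_0(T,e)=\mu_0$ for $T>\kappa$.
\end{lemma}

\pf{Lemma \ref{lem:kappa}} For $0<s\le\delta_0/2$, choose $T$ with $b_s(T,e)\le\mu_s+s^\nu$, and
apply Lemma \ref{lem:remove} with $\delta=2s$. We obtain $\tau(s)$ such that
\begin{equation}\label{tau}
\mu_{s'}\le b_{s'}(\tau(s),e)\le\mu_s-(s'-s)\tau(s)+Cs^\nu,\qquad0\le s'\le2s .
\end{equation}
Write $\phi(s)=(\mu_0-\mu_s)/s\ge0$. The choice $s'=0$ gives
\begin{equation}\label{phitau}
\phi(s)\le\tau(s)+Cs^{\nu-1}.
\end{equation}
For $s\le s'\le2s$, (\ref{tau}) and (\ref{phitau}) imply
\[
s'\phi(s')\ge s\phi(s)+(s'-s)\tau(s)-Cs^\nu\ge s'\phi(s)-Cs^\nu .
\]
Since $\nu>1$, we can iterate over dyadic intervals to get
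$\phi(s)\le\phi(s')+C(s')^{\nu-1}$ for all $0<s\le s'\le\delta_0/2$. Thus $\phi$ has a finite limit
$\kappa$ at zero, which is the first expansion.

The choice $s'=2s$ in (\ref{tau}) gives $\tau(s)\le2\phi(2s)-\phi(s)+Cs^{\nu-1}$. With
(\ref{phitau}), this shows $\tau(s)\to\kappa$. The choice $s'=s$ gives
$b_s(\tau(s),e)\le\mu_s+Cs^\nu$. The second expansion follows because $b_s(T,e)$ is nonincreasing
in $T$ and at least $\mu_s$. Letting $s\to0$ gives $b_0(T,e)=\mu_0$ for $T>\kappa$.

Finally, $M\ge3$ and $|v|^2/2\ge3|v|-9/2$, so $b_0(T,e)\ge3-9T/2$. Hence
$3-9\kappa/2\le\sqrt2$, and $\kappa>1/5$. \qed

\pf{Theorem \ref{thm:slow}} Let $0<|v|<1/\kappa$, so that $|v|<R$. By (\ref{Lbar}) and
Lemma \ref{lem:kappa}, $\bar L(v)=\mu_0|v|$. Write $x=tv$ and $\ell(y)=|y|+|x-y|$, and define
\[
Z=\min_{(y,s)\in\Pi}\big\{\mu_0(\ell(y)-|x|)+(t-\kappa|x|)s\big\}.
\]
The two terms are the cost of a detour through $y$ and the cost of waiting there. In
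Section \ref{sec:app} we show that
\begin{equation}\label{slowlaw}
\lim_{t\to\infty}\Pm(Z>at^\chi)=\exp\big(-\beta a^{\theta+(d-1)/2}\big),\qquad a>0 .
\end{equation}
We work on $\Omega_{C_2t}$ with $C_2$ large. The assumption on $\theta$ means that $\chi>1/2$, so
the error in Proposition \ref{prop:core} is $o(t^\chi)$. Fix $a>0$.

\medskip\noindent\emph{Upper bound.}
Suppose that $Z\le at^\chi$, and let $(y,s)$ attain the minimum. Then $s=O(t^{\chi-1})$ and
$\ell(y)=|x|+O(t^\chi)$, so $t/\ell(y)\to1/|v|>\kappa$. Apply (\ref{upper}) with
$t_1=t|y|/\ell(y)$, and then Lemma \ref{lem:kappa}:
\begin{equation}\label{slowup}
A(t;0,x)\le ts+\ell(y)\,b_s(t/\ell(y),e)+o(t^\chi)=\mu_0|x|+Z+o(t^\chi).
\end{equation}

\noindent\emph{Lower bound.}
Choose $\kappa'>\kappa$ with $\kappa'|v|<1$. Choose $s_0\in(0,1)$ so that
$\mu_s\ge\mu_0-\kappa's\ge\mu_0/2$ for $s\le s_0$. Let $\gamma$ be any path from $0$ to $x$ in time $t$ with
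\begin{equation}\label{cheap}
\cL(\gamma)\le\mu_0|x|+at^\chi .
\end{equation}
It has length $O(t)$. Let $s$ be the smaller of $s_0$ and the minimum of $V$ along $\gamma$. By
(\ref{lower}), every point $y$ of $\gamma$ satisfies
\begin{equation}\label{slowlow}
\cL(\gamma)\ge ts+\mu_s\ell(y)-o(t^\chi).
\end{equation}
Consequently
\[
at^\chi\ge(t-\kappa'|x|)s+\frac{\mu_0}2(\ell(y)-|x|)-o(t^\chi),
\]
and so
\begin{equation}\label{confine}
s=O(t^{\chi-1}),\qquad\ell(y)-|x|=O(t^\chi)\quad\text{for all $y$ on $\gamma$.}
\end{equation}
For large $t$ we have $s<s_0$. Hence there is $(y_0,s)\in\Pi$ with $y_0$ within distance one of
$\gamma$. Use (\ref{slowlow}) at a point of $\gamma$ within distance one of $y_0$, and insert
$\mu_s=\mu_0-\kappa s+o(s)$. We get $\cL(\gamma)\ge\mu_0|x|+Z-o(t^\chi)$.

By (\ref{slowlaw}), $t^{-\chi}Z$ is tight. The two bounds therefore show that
$t^{-\chi}(A(t;0,x)-\mu_0|x|-Z)\to0$ in probability. This proves the convergence in law.

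\medskip\noindent\emph{Moments.}
Let $1\le a\le ct^{1-\chi}$ with $c$ small. By the volume formula (\ref{ellipsoid}), the expected
number of points $(y,s)\in\Pi$ with $\ell(y)-|x|\le at^\chi$ and $s\le at^{\chi-1}$ is at least
$c'a^{\theta+(d-1)/2}$. For any such point $t/\ell(y)>\kappa$, and thus
$b_s(t/\ell(y),e)\le\mu_0$. If one exists, the first inequality in (\ref{slowup}) gives
$A(t;0,x)\le\mu_0|x|+Cat^\chi$. We also have $A(t;0,x)\ge\mu_0|x|-o(t^\chi)$ on $\Omega_{C_2t}$, and
$0\le A(t;0,x)\le Ct$ for every sample. So each moment of $t^{-\chi}(A(t;0,x)-\mu_0|x|)$ is
bounded. This proves (i).

\medskip\noindent\emph{Wandering.}
If $a$ is large, then with probability at least $1-\delta/2$, for large $t$, the event
$\Omega_{C_2t}$ holds and all the paths in (ii) satisfy (\ref{cheap}). By (\ref{confine}) they lie in an
ellipsoid, all of whose points are within $O(t^{(1+\chi)/2})=O(t^\xi)$ of $[0,x]$. Each of them also
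passes within distance one of a point of $\Pi$ whose mark is at most $Ct^{\chi-1}$. For fixed
$h>0$ and large $t$, the expected number of such points within $ht^\xi+1$ of $[0,x]$ is at most
\[
Ch^{d-1}t^{1+(d-1)\xi+\theta(\chi-1)}=Ch^{d-1}.
\]
Taking $h$ small proves (ii). \qed

\section{Proofs of the technical estimates}\label{sec:tech}

This section proves Proposition \ref{prop:core}. Fix $s\in[0,1]$ and write $B=B_s$. None of
the constants below depends on $s$. For $\zeta=(t,z)\in[0,\infty)\times\Rm^d$, put
\[
\|\zeta\|=t+|z|,\qquad h(\zeta)=\Em B(t;0,z).
\]
Stationarity under $\Zm^d$, (\ref{sub}) and (\ref{lip}) give a constant $C_0$ such that
\begin{equation}\label{hsub}
|\Em B(t;x,y)-h(t,y-x)|\le C_0,\qquad h(\zeta+\zeta')\le h(\zeta)+h(\zeta')+C_0 .
\end{equation}
By Fekete's lemma applied to $h+C_0$, the limit $b(\zeta)=\lim_{r\to\infty}h(r\zeta)/r$ exists,
is sublinear, and satisfies
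\begin{equation}\label{fekete}
b\le h+C_0 .
\end{equation}
We first compare $B$ with $h$, and then $h$ with $b$.

\subsection*{Concentration}

\begin{lemma}\label{lem:conc}
If $n\ge1$ and $t+|y-x|\le n$, then for all $a\ge0$,
\[
\Pm\big(|B(t;x,y)-h(t,y-x)|\ge a\sqrt n\big)\le Ce^{-ca^2}.
\]
\end{lemma}

\pf{Lemma \ref{lem:conc}} Write $F=B(t;x,y)$. By (\ref{sub}) and (\ref{length}), a competitor
whose cost is within one of $F$ has length at most $Cn$. Hence $F$ depends on finitely many of
the $\omega_k$. Given $\omega$, choose such a competitor $\Gamma$. Let $I(\omega)$ be the set of lattice
points within distance $\rho$ of $\Gamma$, so that $1\le|I(\omega)|\le Cn$.

Let $\omega'$ be another sample. Apply Lemma \ref{lem:cut} to the closed balls of radius $\rho$
about those $k\in I(\omega)$ for which $\omega_k\ne\omega_k'$. By (A1), the retained pieces have the
same cost in both environments. The rerouted path takes no more time than $\Gamma$. Therefore
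\[
F(\omega')\le F(\omega)+1+2M\rho\,\#\{k\in I(\omega):\omega_k\ne\omega_k'\}.
\]
Choose the weights $\alpha_k=|I(\omega)|^{-1/2}1_{\{k\in I(\omega)\}}$ in the definition of $d_T$. For
any real $p$ and $U=\{F\ge p+1+Ca\sqrt n\}$, we see that $F(\omega)\le p$ implies
$d_T(\omega,U)\ge a$. Theorem \ref{thm:tal} yields
\[
\Pm(F\le p)\,\Pm(F\ge p+1+Ca\sqrt n)\le e^{-a^2/4}.
\]
Taking each of the two thresholds in turn to be a median gives Gaussian bounds on both tails.
The mean is then within $C\sqrt n$ of the median, and (\ref{hsub}) finishes the proof. \qed

Set $\sigma(\ell)=C_*\sqrt{\ell\log\ell}$. Apply Lemma \ref{lem:conc} on a grid of unit spacing and
use (\ref{lip}). If $C_*$ and $\ell_0$ are large, then for $\ell\ge\ell_0$, with probability at least
$1-\ell^{-2}$,
\begin{equation}\label{good}
B(t;x,y)\ge h(t,y-x)-\sigma(\ell)\quad\text{whenever }t+|y-x|\le\ell,\ |x|\le\ell^3 .
\end{equation}
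We may also assume that $C_0\le\sigma(\ell)\le\ell$ for $\ell\ge\ell_0$.

\subsection*{The mean}

A sublinear lower bound for $h$ at one scale persists at all larger scales, with a small loss.

\begin{lemma}\label{lem:persist}
If $\ell_0$ is large enough, the following holds for $\ell\ge\ell_0$. Let $f$ be sublinear on
$[0,\infty)\times\Rm^d$, with $f(\zeta)\le(M+1)\|\zeta\|$ everywhere and
$f(\zeta)\le h(\zeta)+\sigma(\ell)$ for $\|\zeta\|\le\ell$. Then, for all $\zeta$,
\[
f(\zeta)\le b(\zeta)+C\frac{\sigma(\ell)}\ell\|\zeta\| .
\]
\end{lemma}

\pf{Lemma \ref{lem:persist}} Put $\alpha=\sigma(\ell)/\ell$. Let $\zeta=(t,z)$ with
$\|\zeta\|\le\ell^2$, and take a competitor whose cost is within one of $B(t;0,z)$. Its length is at most
$C(\|\zeta\|+1)\le\ell^3$. Cut it into pieces, each with duration plus length at most $\ell$, splitting
jumps if necessary. Account for the unused time by further increments $(t_i,0)$ with $t_i\le\ell$;
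these have cost zero and $h(t_i,0)=0$. We obtain $j\le C(\|\zeta\|/\ell+1)$ increments $\zeta_i$ with
$\|\zeta_i\|\le\ell$ and $\sum\zeta_i=\zeta$. On the event (\ref{good}),
\[
B(t;0,z)+1\ge\sum_i\big(f(\zeta_i)-2\sigma(\ell)\big)\ge f(\zeta)-2j\sigma(\ell).
\]
The complementary event has probability at most $\ell^{-2}$, while $B\ge0$ and
$f(\zeta)\le(M+1)\ell^2$. Taking expectations gives
\[
h(\zeta)\ge f(\zeta)-C_1\alpha\|\zeta\|-C_1\sigma(\ell).
\]
By (\ref{length}), $\|\zeta\|\le h(\zeta)+C_2t$. Define the sublinear function
\[
f_1(\zeta)=\frac{f(\zeta)-C_1C_2\alpha t}{1+C_1\alpha}.
\]
For $\|\zeta\|\le\ell^2$ it satisfies $f_1\le h+C_1\sigma(\ell)\le h+\sigma(\ell^2)$, provided $\ell_0$ is
large. For all $\zeta$ we have
\[
f(\zeta)-C\alpha\|\zeta\|\le f_1(\zeta)\le(M+1)\|\zeta\| .
\]
So $f_1$ satisfies the hypotheses of the lemma at scale $\ell^2$.

Repeat this construction at the scales $\ell_i=\ell^{2^i}$, $i\ge1$, to obtain functions $f_i$. Since
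$\sum_i\sigma(\ell_i)/\ell_i\le C\alpha$, for $\zeta\ne0$ and $r_i=\ell_i/\|\zeta\|$ we have
\[
f(\zeta)-C\alpha\|\zeta\|\le f_i(\zeta)\le\frac{h(r_i\zeta)+\sigma(\ell_i)}{r_i}.
\]
The right side tends to $b(\zeta)$ as $i\to\infty$. \qed

\begin{lemma}\label{lem:mean}
For $n\ge2$ and $\|\zeta\|\le n$, we have $h(\zeta)\le b(\zeta)+C\sqrt{n\log n}$.
\end{lemma}

\pf{Lemma \ref{lem:mean}} Let $\Delta(n)=\sup_{\|\zeta\|\le n}(h(\zeta)-b(\zeta))$, which is at most
$Mn$. Suppose that $\ell=n/(2d+4)\ge\ell_0$, and define
\[
f(\zeta)=\inf\Big\{\sum_i\alpha_i\big(h(\zeta_i)+\sigma(\ell)\big):\
\alpha_i\ge0,\ \|\zeta_i\|\le\ell,\ \sum_i\alpha_i\zeta_i=\zeta\Big\},
\]
where the sums are finite. This function is nonnegative and sublinear, and is at most
$h+\sigma(\ell)$ on $\{\|\zeta\|\le\ell\}$. Since $h(\zeta)\le M\|\zeta\|$, it is at most $(M+1)\|\zeta\|$
everywhere. By Lemma \ref{lem:persist}, $f(\zeta)\le b(\zeta)+C\sigma(n)$ for $\|\zeta\|\le n$.

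Fix such a $\zeta$, and take a representation whose value is at most $f(\zeta)+1$. By
Carath\'eodory's theorem for cones in $\Rm^{d+2}$, we may assume it has at most $d+2$ terms. Then
\[
\zeta'=\sum_i(\alpha_i-\lfloor\alpha_i\rfloor)\zeta_i\qquad\text{satisfies}\qquad\|\zeta'\|\le n/2 .
\]
Using (\ref{hsub}), then the sublinearity of $b$ and (\ref{fekete}), we obtain
\begin{align*}
h(\zeta)&\le\sum_i\lfloor\alpha_i\rfloor\big(h(\zeta_i)+C_0\big)+b(\zeta')+\Delta(n/2)\\
&\le\sum_i\alpha_i\big(h(\zeta_i)+C_0\big)+\Delta(n/2)\le f(\zeta)+1+\Delta(n/2).
\end{align*}
Thus $\Delta(n)\le\Delta(n/2)+C\sigma(n)$. Summing over dyadic scales proves the lemma. \qed

\pf{Proposition \ref{prop:core}} By (\ref{fekete}) and Lemmas \ref{lem:conc} and \ref{lem:mean},
the required bound holds at each fixed $(s,t,x,y)$ outside an event of probability at most
$Cn^{-q-2d-2}$, if its constant is large enough. Take a union bound over a grid with spacing $1/n$ in
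$s$ and unit spacing in $t,x,y$. This grid has at most $Cn^{2d+2}$ points. The Lipschitz bound
(\ref{lip}) extends the estimate to all $(s,t,x,y)$. \qed

\section{Appendix}\label{sec:app}

\pf{Lemma \ref{lem:chain}} Put $j=\lceil C_1\delta^{\theta/d}\ell\rceil$. Represent a cubical well by
its corner in $\Zm^d$, and a spherical well by its center. If $k\ge j$, the first $j$ wells give
distinct points $y_1,\dots,y_j$ with
\[
\sum_{i=1}^j|y_i-y_{i-1}|\le\ell':=\ell+Cj,\qquad y_0=0 .
\]
The indicator of this inequality is at most $e^j\prod_i\exp(-j|y_i-y_{i-1}|/\ell')$. Both the sum of
$\exp(-j|y|/\ell')$ over $\Zm^d$ and its integral over $\Rm^d$ are at most $C(1+\ell/j)^d$. Use
independence in the cube model, and the formula for Poisson factorial moments in the ball model.
The expected number of such sequences of wells is at most
\[
\big(C\delta^\theta(1+\ell/j)^d\big)^j\le\big(C(\delta^{\theta/d}+C_1^{-1})^d\big)^j\le2^{-j},
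\]
if $C_1$ is large and $\delta_0$ is small. This tends to zero as $\ell\to\infty$. When there is no such
sequence, $k\le j-1\le C_1\delta^{\theta/d}\ell$. \qed

\pf{(\ref{restlaw})} The function $N$ changes by $O(1)$ across a cube. The events that a given cube
meeting $\{|y-X|\le Dr\}$ contains a point of this ball with $TV(y)+N(y-X)\le ar$ are independent.
Their probabilities are
\[
(\lambda+o(1))\,T^{-\theta}\big(ar-N(k-X)+O(1)\big)_+^\theta ,
\]
where $Q_k$ is the cube, and these tend to zero uniformly. Since $r^{d+\theta}T^{-\theta}=t^{-\theta}$,
their sum is a Riemann sum converging to $\lambda t^{-\theta}\int_{|y|\le D}(a-N(y))_+^\theta\,dy$. \qed

\pf{(\ref{slowlaw})} For $h\ge0$, the set $\{y:\ell(y)\le|x|+h\}$ is an ellipsoid with foci $0$ and $x$.
Its volume is
\begin{equation}\label{ellipsoid}
c_d\,\frac{|x|+h}2\Big(\frac{2|x|h+h^2}4\Big)^{(d-1)/2}.
\end{equation}
For $h=o(|x|)$ this equals $(1+o(1))\,c_d(|x|/2)^{(d+1)/2}h^{(d-1)/2}$. Put $t'=t-\kappa|x|$ and
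$p=at^\chi$. Then $-\log\Pm(Z>p)$ is the expected number of points of $\Pi$ at which the expression
defining $Z$ is at most $p$. This number is asymptotic to
\begin{align*}
&c_d\Big(\frac{|x|}2\Big)^{(d+1)/2}\int_0^{p/t'}\Big(\frac{p-st'}{\mu_0}\Big)^{(d-1)/2}\theta s^{\theta-1}\,ds\\
&\qquad=\beta\,a^{\theta+(d-1)/2}\;t^{(d+1)/2-\theta+\chi(\theta+(d-1)/2)} .
\end{align*}
The exponent of $t$ vanishes by the definition of $\chi$. \qed

\end{document}
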